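# Cohomological Dimension, the $u$ Invariant, and the Index of a Cohomology Class

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ and every $n\ge 2$ we construct a field of cohomological dimension $n$ whose top mod $p$ cohomology has classes of arbitrarily large index. We also show that, in each degree $n\ge2$, the best bound for the index of a mod 2 class in terms of the $u$ invariant is exponential. The tool is an index reduction formula in Morava $K$-theory.

AMS Subject Classification: 12G05, 11E81, 14C15

Keywords: index, $u$ invariant, symbol length, Rost motive

## Introduction

Answering a question of Parimala, Saltman [Sa] proved that a field of finite $u$ invariant has bounded mod 2 symbol length in every degree. Krashen [Kr] showed, for all primes, that bounds on symbol lengths follow from bounds on the degrees of splitting fields. One would therefore like to know what controls these degrees.

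For the Brauer group, Merkurjev's fields [Me] show that cohomological dimension gives no control, and that the exponential bound coming from the $u$ invariant is attained. His argument uses division algebras, which are not available in higher degree. Adjoining Laurent variables moves his long sums of symbols into higher degree, but the resulting classes are split by a quadratic extension. Here we prove the analogue of his theorem in every degree and at every prime. We know no earlier example of unbounded index, in a degree above two, over a field of finite cohomological dimension.

Our results are lower bounds, and they leave two larger problems unsettled. We do not decide whether $C_r$ fields have bounded index in higher degrees at odd primes (degree two is [Ma]). Nor do we construct the generic forms in $I^n$ which [Sa] has to do without.

Several ideas come from earlier work. The tower of fields is Merkurjev's. The Morava motives of norm varieties were studied by Petrov, Semenov and Sechin [PS], [SS]. For $p=2$, Lavrenov and Sechin [LS] attached invertible Morava motives to cohomology classes and studied their behavior over function fields of quadrics. Their work is the closest to ours. What we add is a numerical index for such motives at all primes, together with its generic lower bound and its preservation in the tower. Proposition 5a) is modeled on [SV], and the count in Lemma 6 is that of Crapo and Rota [CR]. Lemma 7 is a relative of the Conner–Floyd fixed point theorem [CF] and of the degeneration arguments in [ELW].

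All fields contain $\overline{\mathbb Q}$. We fix a prime $p$, identify $\mu_p$ with $\mathbb Z/p$, and write $H^n(E)=H^n(E,\mathbb Z/p)$. A **symbol** is a cup product of classes of degree one. By [Vo], every class is a sum of symbols. The **index** of a class is the greatest common divisor of the degrees of its finite splitting fields. A sum of $t$ symbols has index dividing $p^t$.

Let $\sigma\in H^{m+1}(E)$ be a nonzero symbol, with $m\ge1$, and set
$$d=p^m-1,\qquad b=d/(p-1).$$
We use the following results.

**(I)** ([SJ], [Vo], [KM, §4]) There is a smooth projective geometrically integral variety $X$ of dimension $d$, a **norm variety** of $\sigma$, such that $\sigma_{E'}=0$ if and only if $X_{E'}$ has a closed point of degree prime to $p$. Its characteristic number $s_d(X)$ is divisible by $p$ but not by $p^2$.

**(II)** ([Vo, §5], [KM, §§3–4]) The Chow motive of $X$ with coefficients in $\mathbb Z_{(p)}$ has a summand $R$, the **Rost motive**, which becomes $\bigoplus_{i=0}^{p-1}\mathbb Z_{(p)}(ib)$ over every splitting field of $\sigma$. There is a morphism $R(b)\to R$ which over $\bar E$ is an isomorphism on the $p-1$ Tate summands common to both sides. In the notation of [Vo] it is the composite $M_{p-1}(b)[2b]\to M_{p-2}(b)[2b]\to M_{p-1}$.

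**(III)** ([OVV], [MS, Theorem 2.1]) For every $E'/E$, the kernel of $H^{m+1}(E')\to H^{m+1}(E'(X))$ is generated by $\sigma_{E'}$.

We also need some notation from algebraic cobordism $\Omega^*$, for which the reference is [LM]. Let $\mathbb L$ be the Lazard ring and let $\mathcal O$ be the ring of Witt vectors of $\overline{\mathbb F}_p$. The formal group law with logarithm $\sum_i x^{p^{mi}}/p^i$ is defined over $\mathbb Z_{(p)}$ and satisfies $[p](x)\equiv x^{p^m}\pmod p$. It defines a map $\mathbb L\to\mathcal O$. We call
$$K(Y)=\Omega^*(Y)\otimes_{\mathbb L}\mathcal O$$
the theory of **height** $m$, and regard it as ungraded. We write $\deg$ for pushforward along a projective variety.

The map $\mathbb L\to\mathcal O$ kills $\mathbb L^{-i}$ unless $d$ divides $i$. It therefore kills the decomposables in $\mathbb L^{-d}$, and evaluation on $\mathbb P^d$ shows that it is $s_d/p$ in that degree. By (I), $[X]=\deg(1_X)$ is a unit of $\mathcal O$.

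By the generalized degree formula, $\Omega^*(Y)$ is generated over $\mathbb L$ by desingularizations of subvarieties of $Y$. For $Y$ integral, let $\operatorname{rk}:K(Y)\to\mathcal O$ be restriction to the generic point. It kills $\Omega^{>0}(Y)$ and agrees with pullback to any geometric point.

A **motive** is a pair $M=(W,\pi)$ with $W$ smooth projective and $\pi\in K(W\times W)$ an idempotent correspondence. We put $K(M)=\pi K(W)$ and write morphisms in the direction in which they act on $K$. A motive is **split** if it is a sum of copies of the unit $\mathbf 1$. By [VY], the Rost motive and its decomposition over splitting fields lift to cobordism, and so pass to $K$. The last result we quote is:

**(IV)** ([PS], [SS]) In the theory of height $m$, the Rost motive of a symbol of degree greater than $m+1$ is split.

We only use tensor products $M$ of Rost motives and their duals. Each splits over $\bar E$ and over a regular extension of $E$. So $\bar M=K(M_{\bar E})$ is a free $\mathcal O$ module of finite rank with trivial Galois action, and it does not change when $E$ is enlarged. Let $\Lambda_E(M)\subset\bar M$ be the image of $K(M_E)$, and call its elements **rational**.

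We identify two morphisms when they induce the same map on these modules, and then adjoin images of idempotents. For such a summand $N=\varphi M$ we have $\bar N=\varphi\bar M$ and $\Lambda_E(N)=\varphi\Lambda_E(M)$. We call a morphism **bijective** if it is bijective on the barred modules. Its inverse need not be a morphism.

## The result.

Our goals are the following two theorems.

**Theorem 1.** *For every prime $p$ and every $n\ge2$ there is a field $F$ of cohomological dimension $n$ such that, for every $t$, $H^n(F)$ contains a class of index $p^t$.*

**Theorem 2.** *Let $n\ge2$ and $s\ge1$. Let $2^{f_n(s)}$ be the largest index of a class in $H^n(F,\mathbb Z/2)$, as $F$ runs over the fields with $u(F)=2s+2$. Then*
$$\left\lfloor \frac{s}{2^{n-1}-1}\right\rfloor\le f_n(s)\le s .$$
*The lower bound is reached by a class over a field of cohomological dimension at most $n$.*

Here is the plan. Begin with a sum $\alpha$ of $t$ symbols of degree $n$ whose entries are indeterminates, and kill all symbols of degree $n+1$ by passing to function fields of norm varieties. We cannot follow the index of $\alpha$ through this tower directly, so we follow a substitute.

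Call $N$ a **line** if $\bar N$ has rank one, and define $e_E(N)$ by
$$\Lambda_E(N)=p^{e_E(N)}\bar N .$$
A line is invertible, since evaluation and coevaluation are mutually inverse on barred modules. Working at height $n-1$, we attach a line to each of the $t$ symbols. Every splitting field of $\alpha$ trivializes some product of nontrivial powers of these lines. On the other hand, every such product has $e\ge t$ at the bottom of the tower, and no step destroys this inequality. A transfer then bounds the index from below.

Until Theorem 10 the height $m$ is fixed. We first record how $\Lambda$ changes with the field.

**Lemma 3.** *Let $M$ be a motive over $E$.*

*a) If $E'/E$ is finite, then $[E':E]\Lambda_{E'}(M)\subset\Lambda_E(M)$. Also, $\Lambda$ commutes with directed unions of fields.*

*b) If $Y$ is smooth, projective and geometrically integral, then $\Lambda_{E(Y)}(M)$ consists of the elements $(1\otimes\operatorname{rk})(\bar u)$. Here $u$ runs over $K(M\otimes Y)$ and $\bar u$ is its image in $\bar M\otimes K(Y_{\bar E})$. In particular, purely transcendental extensions do not change $\Lambda$.*

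*c) If $X$ is a norm variety of a symbol of any degree, with Rost motive $R$, then $\Lambda_{E(X)}(M)=(1\otimes\operatorname{rk})\Lambda_E(M\otimes R)$.*

*Proof.* The transfer of a class becomes the sum of its conjugates over $\bar E$, and the Galois action is trivial. Every class is defined over a finitely generated extension. This gives a). Part b) is the surjectivity of restriction to the generic fiber, together with the projective bundle formula.

For c), the projector $\pi$ of $R$ preserves the grading of $\Omega^*(X_{\bar E})$ and is the identity on $\mathrm{CH}^0$. Hence $\operatorname{rk}\circ\pi=\operatorname{rk}$, and b) applies. ∎

Applying an idempotent, we get the same statements for summands of $M$.

Now let $\sigma\in H^{m+1}(E)$ be a nonzero symbol, with norm variety $X$ and Rost motive $R=(X,\pi)$. If $\sigma_{E'}\ne0$, then
$$\deg v\equiv [X]\operatorname{rk}v\pmod p\qquad\text{for all }v\in K(X_{E'}).\tag{1}$$
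Indeed, a variety of dimension strictly between $0$ and $d$ has class $0$ in $\mathcal O$, and the closed points of $X_{E'}$ have degree divisible by $p$.

In [SS], $R$ is the sum of a Tate motive and an indecomposable graded motive. With our coefficients, and without the grading, it decomposes completely.

**Proposition 4.** *We have $R=L_0\oplus\dots\oplus L_{p-1}$, where the $L_j$ are lines and $L_0\cong\mathbf 1$. Each $\bar L_j$ has a generator $\ell_j$ with $\operatorname{rk}\ell_j=1$, and $\deg\ell_j=0$ for $j>0$.*

*Proof.* Choose a basis $h_0,\dots,h_{p-1}$ of the $p$-local cobordism of $R_{\bar E}$, with $h_i$ in degree $ib$. We take $h_0=\pi(1)$, which is rational and has rank $1$. The zero cycle $h_{p-1}$ splits off a Tate summand, so its degree is a unit, and we normalize this degree to be $1$.

In $K$ we have $\operatorname{rk}h_i=0$ for $i>0$ and $\deg h_i=0$ for $0<i<p-1$. By (1), $\deg h_0$ is a unit. Thus
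$$\varepsilon(v)=\frac{\deg v}{\deg h_0}\,h_0$$
is an idempotent endomorphism of $R$, with image $L_0\cong\mathbf 1$. Its kernel $R'$ has the basis
$$g=h_0-(\deg h_0)h_{p-1},\quad h_1,\ \dots,\ h_{p-2},$$
and $\deg$ vanishes on $\bar R'$. If $p=2$ we take $\ell_1=g$ and are done. Assume from now on that $p$ is odd.

Lift the morphism in (II) to a cobordism correspondence $\partial=\pi\partial\pi$. It lowers degrees by $b$, so $\partial^{p-1}$ lies in $\Omega^0(X\times X)_{(p)}$. By the generalized degree formula, its image in $K$ has the form
$$\pi\,(c\cdot1+\psi+\chi)\,\pi ,$$
where $c\in\mathbb Z_{(p)}$, $\psi\in\Omega^d(X\times X)_{(p)}$ and $\chi\in\Omega^{2d}(X\times X)_{(p)}$. In Chow groups $\partial^{p-1}h_{p-1}=ch_0$, so $c$ is a unit. The first term therefore acts as $c'\varepsilon$, with $c'$ a unit.

Since $\mathbb L^{-i}$ maps to zero for $0<i<d$, the other two terms together act by
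$$h_i\mapsto\lambda_ih_i\quad(i>0),\qquad h_0\mapsto\lambda_0h_0+\mu h_{p-1}.$$
Here the $\lambda_i\in\mathbb Z_{(p)}$ are the eigenvalues of $\pi\psi\pi$ on the Chow groups of $R_{\bar E}$. The element $\mu h_{p-1}$ is rational and has rank $0$, so $p$ divides $\mu$ by (1).

The trace of an endomorphism of the Chow motive $R$ is the degree of its intersection with the diagonal, and so is divisible by $p$. Apply this to $\mathrm{id}_R-(\pi\psi\pi-\lambda_0)^{p-1}$. We find that the number of $i$ with $\lambda_i\equiv\lambda_0\pmod p$ is divisible by $p$. Hence all the $\lambda_i$ are congruent, and
$$\partial^{p-1}\equiv c'\varepsilon+\lambda_0\pmod p .$$

It follows that $\partial$ commutes with $\varepsilon$ modulo $p$, so $\partial h_0$ is congruent to a multiple of $h_0$. But $\partial h_0$ comes from cobordism in degree $-b$, so it is a multiple of $h_{p-2}$. Thus $\partial h_0\equiv0$, and $\lambda_0\equiv-c'$ is a unit. So $\delta=(1-\varepsilon)\partial$ is a bijective endomorphism of $R'$.

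Grade $\bar R$ by $\mathbb Z/(p-1)$, with $h_i$ in degree $i$. Then $\bar R'$ has rank one in each degree, and $\delta$ has degree $-1$. Therefore $g,\delta g,\dots,\delta^{p-2}g$ is a basis of $\bar R'$, and $\delta^{p-1}$ is a unit scalar. Rescaling $\delta$, we may assume that this scalar is $1$. The eigenvectors of $\delta$ are then
$$\sum_{i=0}^{p-2}\zeta^{-i}\delta^ig,\qquad\zeta^{p-1}=1 .$$
They have rank $1$, because $\operatorname{rk}$ vanishes in nonzero degrees. The projectors onto them are polynomials in $\delta$ over $\mathcal O$, and they define $L_1,\dots,L_{p-1}$. ∎

Part a) of the next result is the index reduction formula.

**Proposition 5.** *Let $E'/E$ be any field extension.*

*a) For every line $N$ over $E'$, we have $e_{E'(X)}(N)=\min_j e_{E'}(N\otimes L_j)$.*

*b) If $\sigma_{E'}=0$, then every $L_j$ is trivial over $E'$. If $\sigma_{E'}\neq0$, then $e_{E'}(L_j)>0$ for $j>0$.*

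*c) Over $E$, the $L_j$ form a cyclic group of order $p$ under tensor product.*

*Proof.* Part a) follows from Lemma 3c) and Proposition 4. If $\sigma_{E'}=0$, then $R_{E'}$ is split, so every linear map between $\bar R$ and $\mathcal O$ is a morphism. If $\sigma_{E'}\ne0$, then $\ell_j$ is not rational for $j>0$, by (1). This proves b).

For c), consider the morphism $L_j\otimes R\to R$ given by $\ell_j\otimes v\mapsto\pi(\ell_jv)$. Since $\ell_j-1$ is a combination of cobordism classes of positive degree, its matrix in the basis $h_i$ is unipotent triangular. So this morphism is bijective. In the basis $\ell_i$, some term of its determinant must then be a unit. That is, there are a permutation $\tau$ and bijective morphisms
$$L_j\otimes L_i\to L_{\tau(i)},\qquad 0\le i<p.\tag{2}$$
Tensoring these together and cancelling $\bigotimes_iL_i$ gives a bijective morphism $L_j^{\otimes p}\to\mathbf 1$.

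The line $L_j^{\otimes p}$ is trivial over $E(X)$. By a), there is a bijective morphism $\mathbf 1\to L_j^{\otimes p}\otimes L_i$ for some $i$. Composing, we get $e_E(L_i)=0$, so $i=0$ by b). We now have bijective morphisms in both directions, and hence $L_j^{\otimes p}\cong\mathbf 1$.

Next note that, for a line $N$ over any field,
$$N^{\otimes p}\cong\mathbf 1\ \text{ and }\ e(N)=0\quad\text{imply}\quad N\cong\mathbf 1.\tag{3}$$
Indeed, the $(p-1)$st tensor power of a bijective $\mathbf 1\to N$ gives a bijective $N\to\mathbf 1$. By (3), the morphisms (2) are isomorphisms. So the classes of the $L_j$ form a group with at most $p$ elements, in which $L_1$ has order $p$. ∎

We write $L(\sigma)$ for a chosen generator of this group. We make no claim that $L(\sigma)$ is additive in $\sigma$. The following weaker statement is enough.

**Lemma 6.** *Let $\sigma_1,\dots,\sigma_t\in H^{m+1}(E)$ be nonzero symbols whose sum vanishes over $E'$. Then there are integers $c_i$, all prime to $p$, such that $\bigotimes_i L(\sigma_i)^{\otimes c_i}$ is trivial over $E'$.*

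*Proof.* Over $E'$ we have two families of $t$ vectors in $\mathbb F_p$ vector spaces: the $\sigma_i$, and the classes of the $L(\sigma_i)$. For $S\subset\{1,\dots,t\}$, let $E'_S$ be the function field over $E'$ of the product of the norm varieties of the $\sigma_i$ with $i\in S$.

By repeated use of (III), $\sigma_j$ is in the span of these $\sigma_i$ exactly when it vanishes over $E'_S$. By repeated use of Proposition 5 and (3), $L(\sigma_j)$ is in the span of the corresponding $L(\sigma_i)$ exactly when it is trivial over $E'_S$. The two conditions agree by Proposition 5b). Hence the two subfamilies indexed by $S$ have the same rank $r(S)$.

In either family, the number of linear relations supported in $S$ is $p^{|S|-r(S)}$. By inclusion and exclusion, the two families have equally many relations with all coefficients nonzero. The first family has the relation $(1,\dots,1)$. ∎

We turn to the lower bound for generic symbols. Say that $u\in K(M\otimes Y)$ has **value** $w\in\bar M$ if its pullback to every geometric point of $Y$ is $w$. We write $\deg u$ for the image in $\bar M$ of its pushforward along $Y$.

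**Lemma 7.** *Let $F=k(a_1,\dots,a_r)$ be purely transcendental over $k$. Let $Y$ be smooth and projective over $F$, of dimension at most $d$. Assume that $a_1\cup\dots\cup a_r$ vanishes over the function field of each component of $Y$. Then there is a $c(Y)\in\mathcal O$ such that*
$$\deg u\in c(Y)\,w+p\Lambda_k(M)$$
*for every motive $M$ over $k$ and every $u\in K(M\otimes Y)$ with value $w$.*

*Proof.* We use induction on $r$. When $r=0$ the symbol is $1\in\mathbb Z/p$, so $Y$ is empty and we take $c(Y)=0$.

Let $r>0$ and $F'=k(a_1,\dots,a_{r-1})$. By resolution of singularities, $Y$ is the generic fiber of a flat morphism $f:\mathcal Y\to\mathbb P^1_{F'}$ with $\mathcal Y$ smooth and projective over $F'$. We can assume that the fiber over $a_r=0$ is $\sum n_iD_i$, with each $D_i$ smooth and integral.

Extend $u$ to $\tilde u\in K(M\otimes\mathcal Y)$. Pullback to a geometric point is constant on geometric components, so $\tilde u$ also has value $w$. The projective bundle formula shows that $f_*\tilde u$ has the same restriction to the generic point of $\mathbb P^1$ as to the origin. Thus
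$$\deg u=\deg(x\tilde u),\qquad x=c_1\Big(\mathcal O_{\mathcal Y}\big(\textstyle\sum n_iD_i\big)\Big).$$

Let $I$ be the set of $i$ with $n_i$ prime to $p$. Let $x_i$ be the class of $D_i$, and let $y$ be the first Chern class of the divisor $\sum_{i\notin I}(n_i/p)D_i$. Then $x$ is the formal sum of $[p](y)$ and the $[n_i](x_i)$ with $i\in I$. Therefore
$$x=\sum_{i\in I}x_ig_i+pz+y^{p^m},$$
where $z$ and the $g_i$ are power series in these Chern classes. We treat the three terms in turn.

For $i\in I$, the residue of $a_1\cup\dots\cup a_r$ along $D_i$ is $\pm n_i\,a_1\cup\dots\cup a_{r-1}$. So this shorter symbol vanishes over $F'(D_i)$, and the induction hypothesis applies to $D_i$. Now $\deg(x_ig_i\tilde u)$ is the degree of the restriction of $g_i\tilde u$ to $D_i$, and this restriction has value $g_i(0)w$. Hence the degree lies in $c(D_i)g_i(0)w+p\Lambda_k(M)$.

The second term contributes an element of $p\Lambda_{F'}(M)$, which equals $p\Lambda_k(M)$ by Lemma 3b).

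Finally, $\dim\mathcal Y\le d+1=p^m$, so $y^{p^m}$ is the class of a zero cycle. It contributes $\deg(y^{p^m})w$. We can therefore take
$$c(Y)=\sum_{i\in I}c(D_i)g_i(0)+\deg(y^{p^m}),$$
which depends on neither $M$ nor $u$. ∎

**Proposition 8.** *Let $\sigma_1,\dots,\sigma_t$ be symbols of degree $m+1$ whose entries are $t(m+1)$ independent indeterminates over $\overline{\mathbb Q}$. Form each $L(\sigma_i)$ over the field generated by the entries of $\sigma_i$, and let $F$ be the field generated by all the entries. If all $c_i$ are prime to $p$, then*
$$e_F\Big(\bigotimes_iL(\sigma_i)^{\otimes c_i}\Big)\ge t .$$

*Proof.* Let $k$ be generated by the entries of the first $t-1$ symbols, and let $N$ be the product of the first $t-1$ factors. Write $N=\varphi M$ with $M$ a motive over $k$. By induction, $e_k(N)\ge t-1$.

Let $X$ be the norm variety of $\sigma_t$, extended to $F$. Lemma 7, with $M=\mathbf 1$ and $u=1$, gives $[X]\equiv c(X)\pmod p$. So $c(X)$ is a unit.

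The last factor is isomorphic to a summand $L_j$ of the Rost motive of $\sigma_t$, with $j>0$. Suppose $w\otimes\ell_j\in\Lambda_F(N\otimes L_j)$, and represent it by $u\in K(M\otimes X)$. By Proposition 4, $u$ has value $w$ and $\deg u=0$. Lemma 7 gives $w\in p\Lambda_k(M)$. Applying $\varphi$, we get $w\in p\Lambda_k(N)\subset p^t\bar N$. ∎

It remains to check that this inequality survives the extensions used in the tower.

**Lemma 9.** *Let $N$ be a line over $E$, and let $t\ge1$.*

*a) If $Y$ is a norm variety of a symbol of degree greater than $m+1$, then $e_{E(Y)}(N)=e_E(N)$.*

*b) If $Y$ is a smooth projective hypersurface of degree $p$ and dimension $D>2td$, then $e_{E(Y)}(N)\ge\min(e_E(N),t)$.*

*Proof.* Part a) follows from (IV) and Lemma 3c).

For b), let $\iota:Y\to\mathbb P^{D+1}$ be the inclusion and let $h$ be the hyperplane class. We claim that every $v\in K(Y_{\bar E})$ satisfies
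$$\iota_*v\equiv[p](h)\,q(h)\pmod{h^{td+2}}\tag{4}$$
for some $q\in\mathcal O[h]$ with $q(0)=\operatorname{rk}v$.

By linearity we may assume that $v$ is a cobordism class. Everything is defined over a countable field, so we may work over $\mathbb C$ and pass to complex cobordism. Nothing is lost, because the two theories agree on projective space.

By the Lefschetz theorem, the integral cohomology of $Y$ in degrees below $D$ is generated by powers of $h$. The Atiyah–Hirzebruch spectral sequence then gives $v=q(h)+v'$, where $v'$ has skeletal filtration at least $D$. Restricting to a point gives $q(0)=\operatorname{rk}v$. We have $\iota_*q(h)=[p](h)q(h)$. The class $\iota_*v'$ has filtration at least $D+2>2td+2$, so it is divisible by $h^{td+2}$. This proves (4).

Write $[p](h)=h^{d+1}+phU(h)$. In $(\mathcal O/p^t)((h))$ this series has the inverse
$$\sum_{k=0}^{t-1}(-pU(h))^k\,h^{-(k+1)d-1},$$
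whose pole has order at most $td+1$. Let $\rho(f)$ be the constant term of $f/[p](h)$. Then $\rho$ kills all multiples of $h^{td+2}$, so it defines a linear map $K(\mathbb P^{D+1})\to\mathcal O/p^t$. By (4),
$$\rho(\iota_*v)\equiv\operatorname{rk}v\pmod{p^t}.$$

Now write $N=\varphi M$ and let $u\in K(M\otimes Y)$. We have $\iota_*u=\sum u_jh^j$ with $u_j\in K(M)$. Therefore
$$(1\otimes\operatorname{rk})(\bar u)\equiv\sum_j\rho(h^j)\,\bar u_j\pmod{p^t\bar M}.$$
By Lemma 3b), $\Lambda_{E(Y)}(M)\subset\Lambda_E(M)+p^t\bar M$. Applying $\varphi$ proves b). ∎

Theorems 1 and 2 both come from the next statement. A form is called nonsingular if it defines a smooth projective hypersurface.

**Theorem 10.** *Let $p$ be a prime, let $n\ge2$, and let $s$ be a positive integer or $\infty$. There is a field $F$ with the following properties.*

*a) The absolute Galois group of $F$ is a pro-$p$ group of cohomological dimension at most $n$.*

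*b) Every nonsingular form of degree $p$ over $F$ in more than $2s+2$ variables has a nontrivial zero.*

*c) Whenever $2\le j\le n$, $t\ge1$ and $t(p^{j-1}-1)\le s$, the group $H^j(F)$ contains a sum of $t$ symbols of index exactly $p^t$.*

*Proof.* For each pair $(j,t)$ as in c), take $t$ symbols $\sigma_1,\dots,\sigma_t$ of degree $j$ in new indeterminates, and let $\alpha_{j,t}$ be their sum. Let $F_0$ be the field generated over $\overline{\mathbb Q}$ by all these indeterminates. Let $\mathcal N_{j,t}$ be the set of lines $\bigotimes_iL(\sigma_i)^{\otimes c_i}$ with all $c_i$ prime to $p$, formed in the theory of height $j-1$.

Call an extension $E/F_0$ **good** if $e_E(N)\ge t$ for every such pair $(j,t)$ and every $N\in\mathcal N_{j,t}$. The field $F_0$ is good by Proposition 8 and Lemma 3b). By Lemma 3a), goodness passes to directed unions and to finite extensions of degree prime to $p$. By Lemma 9, it passes to function fields of norm varieties of symbols of degree $n+1$. It also passes to function fields of smooth hypersurfaces of degree $p$ and dimension greater than $2s$.

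Given a good field $F_i$, well order its symbols of degree $n+1$ and its nonsingular forms of degree $p$ in more than $2s+2$ variables. Pass successively to the corresponding function fields, skipping symbols which have already vanished. Then take the fixed field of a Sylow $p$ subgroup of the absolute Galois group. The result is a good field $F_{i+1}$.

The union $F$ of the $F_i$ is good and satisfies b). Its absolute Galois group is a pro-$p$ group. All its symbols of degree $n+1$ vanish, so $H^{n+1}(F)=0$. This gives a).

Suppose a finite extension $E/F$ splits $\alpha_{j,t}$. By Lemma 6, some $N\in\mathcal N_{j,t}$ is trivial over $E$. By Lemma 3a),
$$[E:F]\,\bar N\subset\Lambda_F(N)\subset p^t\bar N .$$
So $p^t$ divides $[E:F]$. Adjoining a $p$th root of one entry from each symbol splits $\alpha_{j,t}$, so its index is exactly $p^t$. ∎

*Proof of Theorem 1.* Take $s=\infty$ in Theorem 10. Since $H^n(F)\ne0$, the cohomological dimension is exactly $n$. ∎

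*Proof of Theorem 2.* By [OVV], a nonzero class in $H^n(F,\mathbb Z/2)$ is the image of an anisotropic form $q\in I^n$, say of dimension $D$. A suitable quadratic extension lowers the anisotropic dimension by at least $2$. By the Arason–Pfister theorem, the form is hyperbolic once this dimension is below $2^n$. So the index divides $2^{D/2+1-2^{n-1}}$. Taking $D\le2s+2$ gives the upper bound.

Now take the field of Theorem 10 with $p=2$. By b), $u(F)\le2s+2$. By c) with $j=2$, there is a class in $H^2(F)$ of index $2^s$, and the bound just proved forces $u(F)\ge2s+2$. By c) with $j=n$, this field gives the lower bound. ∎

The classes $\alpha_{j,t}$ are also long in a stronger sense than those obtained from Laurent series. Such a class has symbol length exactly $t$, and it lies in no ideal generated by $t-1$ classes of degree one. Over an extension of degree $p^e$, its symbol length is still at least $t-e$. A failure of any of these statements would give a splitting field of degree less than $p^t$.
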